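\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\NL}{\mathsf{NL}}
\newcommand{\UL}{\mathsf{UL}}
\newcommand{\LogDCFL}{\mathsf{LogDCFL}}
\newcommand{\UTISP}{\mathsf{UTISP}}
\newcommand{\NSPACE}{\mathsf{NSPACE}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\tg}{\mathrm{tag}}
\newcommand{\ask}{\mathrm{ask}}
\newcommand{\step}{\mathrm{step}}
\newcommand{\Eval}{\textnormal{\textsc{Eval}}}
\newcommand{\Run}{\textnormal{\textsc{Run}}}
\newcommand{\Fetch}{\textnormal{\textsc{Fetch}}}
\newcommand{\Report}{\textnormal{\textsc{Report}}}

\title{\bf On Saving Space with Unambiguity:\\
Deterministic Context-Free Languages and RAMs}
\author{Claude}
\date{Autonomous unpublished manuscript}

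\begin{document}
\maketitle

\begin{abstract}
We use min-unique weight functions to reduce the space needed by
adaptive recursion.
\begin{itemize}
\item[-] Every deterministic context-free language, and every language
  in $\LogDCFL$, is decided by an unambiguous machine in polynomial
  time and $O(\log^{3/2} n)$ space. The exponent in the space bound had
  stood at $2$ since 1965, even for nondeterministic machines with no
  time limit.
\item[-] A word RAM running in time $t$ can be simulated in unambiguous
  space $O(\sqrt t\,\log^2 t)$.
\item[-] Consequently, some context-sensitive language cannot be decided
  by a word RAM in time $O(n^2/\log^5 n)$, and neither can universality
  of regular expressions.
\end{itemize}
\end{abstract}

\section{Introduction}

How much space is needed to recognize a deterministic context-free
language? Lewis, Stearns, and Hartmanis showed in 1965 that
$O(\log^2 n)$ is enough for all context-free languages \cite{LSH65}.
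Cook showed that for the deterministic ones this bound can be met in
polynomial time \cite{Cook79}. The problem we address is whether the
exponent $2$ can be lowered. To our knowledge, no bound
$O(\log^{2-\epsilon} n)$ has been obtained, even with nondeterminism and
unlimited time.

The class $\LogDCFL$ consists of the languages that reduce in logspace
to a deterministic context-free language. Its relation to $\NL$ is
unknown. Cook, McKenzie, Wehr, Braverman, and Santhanam proposed one of
its members, the tree evaluation problem, as a candidate for a problem
outside $\NL$ \cite{CMWBS12}. Cook and Mertz then solved tree evaluation
in deterministic space $O(\log n\log\log n)$ by letting all levels of a
recursion share the same registers \cite{CM24}; see \cite{HPR26} for a
later variant. In tree evaluation the recursive calls are fixed in
advance. The recursion that describes a pushdown automaton is
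{\em adaptive}: the answer to one call determines the argument of the
next. The Cook--Mertz bound is not known to extend to $\LogDCFL$.

Adaptivity is also an obstacle in simulating time by space. Hopcroft,
Paul, and Valiant simulated multitape Turing machine time $t$ in space
$O(t/\log t)$ \cite{HPV77}, and their logarithmic saving was carried over
to random-access and pointer machines \cite{PR81,HLMW86}. Williams used
tree evaluation to reach space $O(\sqrt{t\log t})$ for multitape machines
\cite{Williams25}. He deduced that some context-sensitive languages need
almost quadratic time on such machines. His simulation covers
random-access machines with an oblivious access pattern, and he left the
general case open.

Our approach has a parallel in the study of unambiguous logspace. Reinhardt and
Allender obtained unambiguous algorithms from weights under which the
minimum-weight path is unique \cite{RA00}. Pavan, Tewari, and
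Vinodchandran showed that such {\em min-uniqueness} characterizes
$\NL=\UL$. They also proved $\mathsf{ReachFewL}\subseteq\UL$ by starting
from exponentially large weights and reducing them modulo small primes,
as in \cite{FKS84}, without losing min-uniqueness \cite{PTV10}. Hoza has
recently proved $\NL=\UL$; see \cite{PV26}, which extends his method to
$\mathsf{LogCFL}$. These works use weights to remove ambiguity. We use
them to remove storage.

\subsection*{Our Results}

\subsubsection*{Sharing the workspace of a recursion}

A recursive procedure normally keeps its workspace while it waits for a
call to return. We let it erase the workspace and guess it again when it
is needed. The guesses are given small weights under which the correct
sequence of guesses is the unique minimum. The total weight can be
measured from a few stored bits and from registers that are shared by
all levels.

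\vspace{2mm}
\noindent{\em Result 1}. Consider a recursion of depth $d$ in which each
invocation uses $w$ bits of workspace and makes $q$ adaptive calls, with
arguments and answers of $\lambda$ bits. It can be evaluated
unambiguously in space
$O\bigl(w\log q+d(\lambda+\log q\,\log (wq))\bigr)$.
\vspace{2mm}

The usual evaluation takes space $dw$. The precise statement,
Theorem~\ref{main}, allows a somewhat larger workspace if it is used like
a stack.

\subsubsection*{Complexity of $\LogDCFL$}

We apply Theorem~\ref{main} to the parallel algorithm of Dymond and
Ruzzo \cite{DR00}, taking $\sqrt{\log n}$ parallel steps as one level of
the recursion.

\vspace{2mm}
\noindent{\em Result 2}. Every language in $\LogDCFL$ is decided by an
unambiguous machine that runs simultaneously in polynomial time and
$O(\log^{3/2} n)$ space.
\vspace{2mm}

This settles the question above for nondeterministic space. We do not
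obtain a deterministic bound, and we do not treat general context-free
languages.

\subsubsection*{Square-root space is sufficient for RAMs}

For random-access machines we take $\sqrt t$ steps as one level. The
workspace is then large, but a call passes only an address and returns
only a word.

\vspace{2mm}
\noindent{\em Result 3}. Word RAM time $t$ can be simulated in
unambiguous space $O(\sqrt t\,\log^2 t)$.
\vspace{2mm}

Williams's question concerns deterministic space, and Result 3 answers
only its unambiguous version. That version is enough to extend his lower
bound for context-sensitive languages to RAMs.

\vspace{2mm}
\noindent{\em Result 4}. There is a context-sensitive language that no
word RAM decides in time $O(n^2/\log^5 n)$. The same holds for
universality of regular expressions.
\vspace{2mm}

Several other ingredients are borrowed. Lemma~\ref{tag} rests on the
convexity argument of Behrend \cite{Behrend46}, in the form used to
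construct graphs made of induced matchings \cite{RS78,FLNRRS02}. Working
in occupied registers and restoring them is the idea of catalytic
computation \cite{BCKLS14,CM24}. The recursion on midpoints follows
Bennett's reversible simulation \cite{Bennett89}. Reusing one resource
across $\sqrt{\log n}$ groups of $\sqrt{\log n}$ levels follows Saks and
Zhou \cite{SZ99}, and cutting time into blocks follows
\cite{HPV77,Williams25}.

\section{Machines and Recursions}

Logarithms are to base 2, the input $x$ has length $n$, and bit
positions are numbered from $0$. We identify $\{0,1\}^w$ with the
integers $0,\dots,2^w-1$.

\begin{definition} ({\bf Unambiguous computation})
\begin{itemize}
\item[-] $\UTISP(T,S)$ is the class of languages accepted by
  nondeterministic machines that have at most one accepting path on each
  input and use time $O(T)$ and space $O(S)$ on all paths.
\item[-] A path of a machine may {\em abort}. A path that ends without
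  aborting is {\em complete}. A machine {\em computes $f$ unambiguously}
  if on each input $x$ it has exactly one complete path, and this path
  outputs $f(x)$.
\end{itemize}
\end{definition}

An unambiguous computation of the characteristic function of a language
places both the language and its complement in the corresponding class
$\UTISP(T,S)$.

For $k\geq 1$, let $\nu(k)$ be the position of the lowest 1 in the binary
expansion of $k$. For $i\geq0$, let $P(i)$ be the set of positive numbers
of the form $2^s\lfloor i/2^s\rfloor$ with $s\geq 0$. For example,
$P(13)=\{13,12,8\}$ and $P(0)=\emptyset$. The map $\nu$ is a bijection
from $P(i)$ to the positions of the 1s of $i$.

\begin{definition}\label{rec} ({\bf Recursions})
Let $d\geq1$, let $q=2^r\geq 2$, and let $w\geq\lambda\geq\log(2ndq)$. A
{\em $(d,q,w,\lambda)$-recursion} on input $x$ consists of a function
$F_0:\{0,1\}^\lambda\to\{0,1\}^\lambda$ and total maps $\ask_e$ and
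$\step_e$ for $1\leq e\leq d$. It defines functions
$F_e:\{0,1\}^\lambda\to\{0,1\}^\lambda$ as follows. Given $y$, put, for
$i=0,\dots,q-1$,
\begin{align*}
 z_i&=\ask_e\bigl(y,i,(c_k)_{k\in P(i)}\bigr)\in\{0,1\}^\lambda,\\
 c_{i+1}&=\step_e\bigl(y,i,(c_k)_{k\in P(i)},F_{e-1}(z_i)\bigr)
   \in\{0,1\}^w .
\end{align*}
Then $F_e(y)$ is the first $\lambda$ bits of $c_q$.

We require that one deterministic machine with access to $x$ computes
the parameters, $F_0$, and all the maps in space $O(wr)$ and time $\tau$,
where $\tau\geq n+d+q+w$.
\end{definition}

Since $i\in P(i)$ for $i\geq1$, this includes ordinary procedures in
which $c_i$ is the whole workspace after $i$ calls. Access to the other
members of $P(i)$ will let us handle a stack in Section~\ref{dcfl}.

\section{Min-unique Weights for Guesses}\label{weights}

Suppose that a machine guesses a string $c\in\{0,1\}^w$ several times and
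forgets each guess after using it. If a guess $a$ has weight $(a-c)^2$,
then the sequence $c,c,\dots,c$ is the unique one of minimum weight.
These weights take more space than $c$ itself. We pass
to residues modulo small primes; a similar step appears in \cite{PTV10}. In that paper there are few paths, so one
prime separates them all. Here there are exponentially many wrong
guesses, so we add up the contributions of several primes.

Fix $w$ and $q$ as in Definition~\ref{rec}. Let $B=wq$ and
$m=\lceil w/\log B\rceil$, and let $p_1<\dots<p_m$ be the first $m$ primes
greater than $B$. Their product exceeds $2^w$. Since $m\leq B$, the prime
$p_m$ is among the first $2B$ primes, so $p_m\leq 4B^2$. Define
\[
 u(a)=(a\bmod p_1,\dots,a\bmod p_m)\in\mathbb Z^m,
 \qquad \wt_c(a)=\|u(a)-u(c)\|^2 ,
\]
where the norm is Euclidean. Then $0\leq\wt_c(a)\leq mp_m^2$. By the
Chinese remainder theorem, $\wt_c(a)=0$ only if $a=c$. The weight is an
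inner product: $\wt_c(a)=\langle U(a),V(c)\rangle$, where
\[
 U(a)=\bigl(u(a),\ \|u(a)\|^2,\ 1\bigr),\qquad
 V(c)=\bigl(-2u(c),\ 1,\ \|u(c)\|^2\bigr).
\]

Let $Q=q^2mp_m^2+1$. A {\em register} holds a vector
$R\in\mathbb Z_Q^{m+2}$, and the {\em tag} of $R$ for $c$ is
\[
 \tg(c,R)=\langle R,V(c)\rangle \bmod Q .
\]
A tag has $O(\log(wq))$ bits. A register has $O((m+2)\log B)=O(w)$ bits,
because $\log q\leq w$. All of these quantities are computable in space
$O(w)$ and time polynomial in $wq$.

A machine can record a guess $a$ by adding $U(a)$ to a register, without
knowing $c$. Two tags then test all the recorded guesses at once,
whatever the register held initially.

\begin{lemma}\label{tag}
Let $R\in\mathbb Z_Q^{m+2}$, $\sigma\in\{1,-1\}$, $N\leq q^2$, and
$c,a_1,\dots,a_N\in\{0,1\}^w$. Then
\[
 \tg\Bigl(c,\,R+\sigma\sum_{l=1}^N U(a_l)\Bigr)=\tg(c,R)
 \quad\Longleftrightarrow\quad a_1=\dots=a_N=c .
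\]
\end{lemma}

\begin{proof}
The two tags differ by $\sigma\sum_l\wt_c(a_l)$ modulo $Q$. The sum has
nonnegative terms and is less than $Q$. So it vanishes modulo $Q$ exactly
when every term is zero.
\end{proof}

\section{Sharing the Workspace of a Recursion}

\begin{theorem}\label{main}
For a $(d,q,w,\lambda)$-recursion, $F_d(y)$ can be computed unambiguously
from $x$ and $y$ in time $q^{2d}\tau^{O(1)}$ and space
\[
 O\bigl(w\log q+d\,(\lambda+\log q\,\log(wq))\bigr).
\]
\end{theorem}

\begin{proof}
No string $c_k$ will be kept during a recursive call. It is guessed
whenever it is needed, and the guesses are tested by Lemma~\ref{tag}. The
tags for this test are obtained by repeating the part of the computation
that produced $c_k$.

\paragraph{The algorithm.}
There are $r=\log q$ global registers $R_0,\dots,R_{r-1}$, initially zero.
The procedure $\Eval(0,y)$ returns $F_0(y)$. For $e\geq1$, $\Eval(e,y)$
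stores $e$ and $y$ and returns $\Run(0,r)$. The following subroutines
refer to the stored $e$ and $y$. Put $N_j=2\cdot4^j$, and note that
$N_j\leq q^2$ for $j<r$.

\begin{itemize}
\item[-] $\Fetch(i)$. For each $k\in P(i)$, guess $a_k\in\{0,1\}^w$ and
  add $U(a_k)$ to $R_{\nu(k)}$. Return $(a_k)_{k\in P(i)}$. We call $a_k$
  a {\em guess for $k$}.

\item[-] $\Report(k,c)$. If $k<q$, return $\tg(c,R_{\nu(k)})$. If $k=q$,
  return the first $\lambda$ bits of $c$.

\item[-] $\Run(i,0)$, for $0\leq i<q$.
  \begin{enumerate}
  \item[(a)] Set $z=\ask_e(y,i,\Fetch(i))$ and erase the guesses.
  \item[(b)] Set $v=\Eval(e-1,z)$.
  \item[(c)] Set $c=\step_e(y,i,\Fetch(i),v)$. Return $\Report(i+1,c)$,
    erasing $c$ and the guesses.
  \end{enumerate}

\item[-] $\Run(i,j)$, for $1\leq j\leq r$ and $i<q$ a multiple of $2^j$.
  Let $k=i+2^{j-1}$.
  \begin{enumerate}
  \item Set $\theta=\Run(i,j-1)$.
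  \item Set $\rho=\Run(k,j-1)$.
  \item Abort unless $\Run(i,j-1)$ returns $\theta$.
  \item Guess $a\in\{0,1\}^w$, subtract $N_{j-1}U(a)$ from $R_{j-1}$, and
    erase $a$.
  \item Abort unless $\Run(i,j-1)$ returns $\theta$.
  \item Return $\rho$.
  \end{enumerate}
\end{itemize}

\paragraph{Correctness.}
We prove the following by induction on $e$.
\begin{quote}
$(*_e)$ For every $y$ and all initial register contents, $\Eval(e,y)$ has
exactly one complete execution. This execution returns $F_e(y)$ and
restores every register.
\end{quote}
The statement $(*_0)$ is immediate. Assume $(*_{e-1})$, fix $y$, and let
$c_1,\dots,c_q$ be the strings in the definition of $F_e(y)$. From now on,
calls to $\Fetch$ and guesses mean those made at level $e$, outside the
calls to $\Eval(e-1,\cdot)$. The first claim does not assume that any
guess is correct.

\begin{claim}\label{book}
Consider a complete execution of $\Run(i,j)$, and let $j\leq s<r$. If bit
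$s$ of $i$ is 0, the net change to $R_s$ is zero. Otherwise $s=\nu(k)$ for
one $k\in P(i)$. In that case exactly $N_j$ guesses are made for $k$, and
the net change to $R_s$ is the sum of $U(a)$ over these guesses $a$.
\end{claim}

The execution unfolds into $4^j$ calls $\Run(i',0)$ with
$i\leq i'<i+2^j$, each of which calls $\Fetch(i')$ twice. Every such $i'$
agrees with $i$ in all positions from $j$ upward. Hence the members $k$ of
$P(i')$ with $\nu(k)\geq j$ are exactly the members of $P(i)$. All
executions of line 4 affect registers of index below $j$. By $(*_{e-1})$,
a completed call to $\Eval(e-1,z)$ has no net effect, even if $z$ was
computed from wrong guesses. This proves Claim~\ref{book}.

If $i+2^j<q$, then $\nu(i+2^j)$ is the lowest position $s\geq j$ at which
$i$ has a 0. So the register read by $\Report(i+2^j,\cdot)$ is among those
with no net change.

Call an execution of $\Run(i,j)$ {\em honest} if, for each $k\in P(i)$,
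every guess for $k$ equals $c_k$. No condition is placed on its other
guesses.

\begin{claim}\label{honest}
For all initial register contents, $\Run(i,j)$ has exactly one complete
honest execution. It restores $R_0,\dots,R_{j-1}$ and returns
$\Report(i+2^j,c_{i+2^j})$, evaluated on the initial contents.
\end{claim}

We use induction on $j$. For $j=0$, honesty fixes the results of both
calls to $\Fetch$, so $z=z_i$. By $(*_{e-1})$, line (b) has one complete
execution, and it gives $v=F_{e-1}(z_i)$. Thus $c=c_{i+1}$. The register
read by $\Report$, if any, still has its initial contents.

Let $j\geq1$ and $k=i+2^{j-1}$. Then $k<q$, $\nu(k)=j-1$, and
$P(k)=P(i)\cup\{k\}$. Let $R$ be the initial contents of $R_{j-1}$, and
consider any complete honest execution.

The calls in lines 1, 3, and 5 are honest executions of $\Run(i,j-1)$.
Bit $j-1$ of $i$ is 0, so by Claim~\ref{book} none of them changes
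$R_{j-1}$. By induction, each returns the tag for $c_k$ of the contents
that $R_{j-1}$ has when it is called. This holds whatever line 2 may have
done to the lower registers, since the induction hypothesis covers all
initial contents. In particular, $\theta=\tg(c_k,R)$.

By Claim~\ref{book}, line 2 changes $R_{j-1}$ to $R+\sum_l U(a_l)$, where
the $a_l$ are its $N_{j-1}$ guesses for $k$. The test in line 3 succeeds,
so Lemma~\ref{tag} shows that every $a_l$ equals $c_k$. The guesses for
members of $P(i)$ are correct by assumption. Hence line 2 is an honest
execution of $\Run(k,j-1)$.

At this point $R_{j-1}$ holds $R'=R+N_{j-1}U(c_k)$, and
$\tg(c_k,R')=\theta$. The test in line 5 says that
$\tg(c_k,R'-N_{j-1}U(a))=\theta$. By Lemma~\ref{tag} with $\sigma=-1$, the
guess in line 4 is $a=c_k$.

Thus all four calls are honest and the remaining guess is forced. By
induction there is at most one complete honest execution. Conversely,
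choose the complete honest execution of each of the four calls and guess
$a=c_k$. Both tests then succeed by Lemma~\ref{tag}, so such an execution
exists. In it, line 4 restores $R_{j-1}$, and each call restores the lower
registers. The returned value $\rho$ is $\Report(i+2^j,c_{i+2^j})$
evaluated on the contents at the start of line 2. By Claim~\ref{book},
line 1 did not change the register that this reads. This proves
Claim~\ref{honest}.

Since $P(0)$ is empty, every execution of $\Run(0,r)$ is honest.
Claim~\ref{honest} with $i=0$ and $j=r$ is therefore $(*_e)$.

\paragraph{Space.}
The registers take $O(wr)$ bits. The guesses and the computation of
$F_0$, $\ask_e$, $\step_e$, and the tags take $O(wr)$ bits of scratch
space. Nothing is kept there during a recursive call, so one scratch area
serves all levels.

Each active invocation of $\Eval$ also keeps $e,y,z,v$, which take
$O(\lambda)$ bits, and at most $r+1$ frames of $\Run$. A frame holds $i$,
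$j$, a line number, $\theta$, and $\rho$. This is $O(\log(wq))$ bits,
except that $\rho$ has $\lambda$ bits when $i+2^j=q$. A frame holds $\rho$
only after its line 2, and all calls $\Run(i',j')$ nested in its lines 3
and 5 have $i'+2^{j'}<q$. So at most one frame per invocation holds a
$\lambda$-bit $\rho$ at any time. Each level therefore takes
$O(\lambda+r\log(wq))$ bits.

\paragraph{Time.}
On any path, complete or not, an invocation of $\Eval$ makes at most
$4^r=q^2$ calls to $\Eval$ and spends time $\tau^{O(1)}$ outside them.
There are at most $2q^{2d}$ invocations in all.
\end{proof}

The argument $y$ is stored explicitly, and this is why $\Run(0,r)$ needs
no honesty assumption. It is also what makes it safe to lend a call
registers that hold guesses not yet tested. The applications balance the
cost of the stored arguments against the cost of the registers.

\section{$\LogDCFL\subseteq\UTISP(n^{O(1)},\log^{3/2}n)$}\label{dcfl}

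We start from the parallel algorithm of Dymond and Ruzzo. A
concurrent-read, owner-write PRAM (CROW-PRAM) has synchronous processors
that run a common program. Each processor knows its index, and its
{\em state} consists of a constant number of words. In one step it reads a
constant number of memory cells, applies an operation computable in space
linear in the word length, and updates its state and possibly a cell. Any
processor may read any cell. A cell may be written only by its
{\em owner}, which is computable in logspace from the address and $1^n$.
We regard local memory as cells owned by the processor concerned.

\begin{theorem}[\cite{DR00}]\label{DR}
Every language in $\LogDCFL$ is decided in $O(\log n)$ steps by a
CROW-PRAM with $n^{O(1)}$ processors and with words and addresses of
$O(\log n)$ bits.
\end{theorem}

\begin{theorem}\label{logdcfl}
The characteristic function of every language in $\LogDCFL$ can be
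computed unambiguously in polynomial time and $O(\log^{3/2}n)$ space.
\end{theorem}

\begin{proof}
Take the machine of Theorem~\ref{DR}. Let $T=O(\log n)$ bound its running
time, and let it idle after halting. Choose $\lambda=O(\log n)$ large
enough for Definition~\ref{rec} and for encoding the names and contents of
processors and cells. Let $G_s(y)$ be the state of the processor, or the
contents of the cell, named $y$ after $s$ steps. If $y$ names nothing, let
$G_s(y)=0$. The function $G_0$ is computable in logspace.

For $s\geq1$, we can compute $G_s(y)$ in logspace with a constant number
of adaptive queries to $G_{s-1}$; this recurrence is also from
\cite{DR00}. If $y$ is a processor, query its state and then the cells it
reads. If $y$ is a cell, do the same for its owner, which determines
whether and what the owner writes to $y$, and query the old contents of
$y$. Add dummy queries so that there are always exactly $\kappa$, where
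$\kappa\geq2$ is a constant power of 2. Malformed answers are replaced by
a default, so that the computation is defined for all answers.

Let $g=\lceil\sqrt{\log n}\,\rceil$, $d=\lceil T/g\rceil$, $q=\kappa^g$, and
$w=\kappa\lambda$. We show that the functions $F_e=G_{eg}$ form a
$(d,q,w,\lambda)$-recursion.

Unfolding the recurrence for $F_e(y)$ through $g$ steps gives a complete
$\kappa$-ary tree of height $g$. Its leaves are queries to $F_{e-1}$.
Number them $0,\dots,q-1$ in the order of depth-first evaluation, and
write $i=\sum_{j<g}i_j\kappa^j$ in base $\kappa$. When leaf $i$ is reached,
its ancestor at height $j+1$ has received exactly $i_j$ answers. Let
$A_j(i)$ be the list of these answers. For $0<k<q$, define $c_k=A_j(k)$,
where $j$ is the lowest position with $k_j\neq0$. Define $c_q=F_e(y)$. Pad
all these strings to $w$ bits.

Suppose that $i_j\neq 0$, and let $k=\kappa^j\lfloor i/\kappa^j\rfloor$.
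Since $\kappa$ is a power of 2, we have $k\in P(i)$. Leaves $k$ and $i$ lie
under the same child of the same node at height $j+1$, so
$A_j(i)=A_j(k)=c_k$. Thus the tuple $(c_k)_{k\in P(i)}$ supplies every
nonempty list $A_j(i)$.

The map $\ask_e$ starts with the argument $y$ at the root and descends to
leaf $i$. The argument of each node and its list of answers determine its
next query, which is the argument of the next node on the path. The map
$\step_e$ makes the same descent and appends the new answer to the lowest
list. While the current node has all $\kappa$ answers and is not the root,
it computes the value of that node, appends it to the parent's list, and
moves to the parent. If it stops at a node with fewer than $\kappa$
answers, that list is $c_{i+1}$. Otherwise $i=q-1$, and the value of the
root is $c_q$. Both maps are total and use polynomial time and space
$O(g\log n)=O(w\log q)$.

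Apply Theorem~\ref{main} with $y$ the name of the output cell. Both
$\log q$ and $d$ are $O(\sqrt{\log n})$, and
$\log q\,\log(wq)=O(\log n)$. So the space is $O(\log^{3/2}n)$. The time is
polynomial because $q^{2d}\leq\kappa^{2(T+g)}=n^{O(1)}$.
\end{proof}

Taking the configuration graph of this machine gives the following.

\begin{corollary}
Every deterministic context-free language has unambiguous branching
programs of size $2^{O(\log^{3/2}n)}$ and polynomial length.
\end{corollary}

\section{Square-root space is sufficient for RAMs}

By a {\em word RAM} with time bound $t=t(n)\geq n$ we mean a deterministic
random-access machine with words and addresses of $O(\log t)$ bits. Each
instruction takes unit time, reads and writes a constant number of cells,
and applies an operation computable in space $O(\log t)$. We count the
program counter and the machine's own registers as cells. Initially the
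memory holds the input and its length and is otherwise zero. We assume
that $t(n)$ is computable in space $O(\log t)$.

\begin{theorem}\label{ram}
If a word RAM decides a language in time $t$, then its characteristic
function can be computed unambiguously in space $O(\sqrt t\,\log^2t)$.
\end{theorem}

\begin{proof}
Let $b=\lceil\sqrt t\,\rceil$. Let the machine idle after halting, and cut
its computation into $d=b$ blocks of $b$ steps. Let $F_e(y)$ be the contents
of cell $y$ after $e$ blocks. Addresses and contents fit in
$\lambda=O(\log t)$ bits, and $F_0$ is read from the input.

To compute $F_e(y)$, simulate block $e$ while keeping a list of the
addresses written in this block, with their latest values. For each read
of an address $z$, query $F_{e-1}(z)$. Use the value in the list if $z$
occurs there, and use the answer to the query otherwise. At the end of
the block, read $y$ in the same way and return the result.

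This procedure makes $O(b)$ queries. Pad their number to a power of two,
$q=O(b)$. Its state between queries consists of the list, a step counter,
and the progress of the current instruction. So it has $w=O(b\log t)$ bits.
Let $c_i$ be the state after $i$ queries for $0<i<q$, and let $c_q$ be the
padded result. The next query is determined by $y$, $i$, and $c_i$ (by $y$
alone when $i=0$), and the answer then determines $c_{i+1}$. On malformed
states both maps return zero. This is a $(d,q,w,\lambda)$-recursion, and
Theorem~\ref{main} gives space
\[
 O\bigl(b\log t\cdot\log t+b\,(\log t+\log^2t)\bigr)
 =O(\sqrt t\,\log^2t).\qedhere
\]
\end{proof}

For the lower bound we use three known facts. The context-sensitive
languages are those of $\NSPACE(n)$ \cite{Kuroda64}. If $s(n)=o(n)$, then
$\NSPACE(n)\not\subseteq\NSPACE(s(n))$; this is the hierarchy theorem that
follows from closure under complement \cite{Immerman88,Szelepcsenyi88}.
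Finally, for each $L\in\NSPACE(n)$ there are an alphabet $\Sigma$ and a map
from inputs $x$ to regular expressions $E_x$ of length $O(n)$, using union,
concatenation, and star, such that $x\in L$ if and only if $E_x$ does not
denote $\Sigma^*$ \cite{MS72}. The expression describes the strings that
fail to encode an accepting computation on $x$, and a RAM can write it in
time $O(n)$.

\begin{corollary}
There is a context-sensitive language that no word RAM decides in time
$O(n^2/\log^5n)$. For some fixed alphabet $\Sigma$, the same holds for the
problem of deciding whether a regular expression of length $n$ denotes
$\Sigma^*$.
\end{corollary}

\begin{proof}
By Theorem~\ref{ram}, a language decided in this time belongs to
$\NSPACE(n/\sqrt{\log n})$. By the hierarchy theorem, some
$L\in\NSPACE(n)$ does not belong to this class. An algorithm for
universality with the stated running time, applied to $E_x$, would decide
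$L$ in time $O(n^2/\log^5n)$.
\end{proof}

\end{document}
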